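\documentclass[12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Curvature growth of bounded minimal surfaces]{Critical curvature growth of complete bounded minimal surfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yau asked for the asymptotic behaviour of complete bounded minimal surfaces in $\R^3$, whose curvature is necessarily unbounded. We prove that the critical order of growth of the Gauss curvature $K$, in terms of the intrinsic distance $r$, is four. A complete immersed minimal surface with $|K|=O(r^4\log^4r)$ is unbounded. For every $\beta>6$ there is a complete bounded minimal disc with $|K|=O(r^4\log^\beta r)$. The examples come from a labyrinth of nested spheres with flat caps, joined by catenoidal necks.
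\end{abstract}

\maketitle

\section{Introduction}

By a \emph{minimal surface} we mean a connected surface $M$ without boundary, together with a minimal immersion $X:M\to\R^3$. It is \emph{bounded} if $X(M)$ is. We write $K$ for its Gauss curvature and $r$ for the intrinsic distance to a base point.

In 1965, Calabi conjectured that no complete minimal surface is bounded \cite{Cal}. After Jorge and Xavier had found a non-flat complete example in a slab \cite{JX}, Nadirashvili disproved the conjecture in 1996 \cite{Na}. There are now bounded examples that are proper in a convex body \cite{MM}, have a prescribed conformal structure \cite{ADFL}, or have prescribed symmetries \cite{AF}. In 2000, Yau raised three questions on the geometry of such surfaces \cite{Ya}. Two of them concern embeddedness and the spectrum, see \cite{CM} and \cite{BJM}. The third starts from the fact that the curvature has to blow up, and asks for the precise asymptotic behaviour at the ends.

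On the rate of this blow-up, the results known to us all come from the Omori--Yau maximum principle. A complete minimal surface is unbounded if $K$ is bounded \cite{Om} (see \cite{AM} for recent work under this hypothesis). The same holds if $|K|=O(r^2\log^2r)$ \cite{CX} or, more generally, if $K\geq -G(r)$ for a suitably regular $G$ with $\int^\infty G^{-1/2}=\infty$ \cite{PRS}. In the other direction, the constructions above apply approximation theorems infinitely many times, and we know of no explicit bound for the curvature of the resulting surfaces.

We first show that the exponent $2$ can be doubled.

\begin{thmA}
Let $G:[0,\infty)\to[2,\infty)$ be non-decreasing, with
\[
\int_0^\infty\frac{dr}{G(r)^{1/4}}=\infty .
\]
Then every complete minimal surface in $\R^3$ satisfying $K\geq-G(r)$ is unbounded.
\end{thmA}

The proof uses that the codimension is one. Where $|X|$ is almost stationary, the surface is almost horizontal and carries a conformal flat metric. As in the Hartogs--Oka theory of Riemann domains, the logarithm of the distance to the boundary of this flat region is superharmonic. We use it as a barrier.

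Our second result shows that one cannot go further, except by a logarithm.

\begin{thmB}
Let $G:[0,\infty)\to[2,\infty)$ be non-decreasing, with
\[
\int_0^\infty\frac{\sqrt{\log G(r)}}{G(r)^{1/4}}\,dr<\infty .
\]
Then there is a complete bounded minimal surface in $\R^3$, diffeomorphic to a disc, satisfying $K\geq -G(r)$.
\end{thmB}

Thus \emph{a complete bounded minimal surface with $|K|=O(r^p)$ exists if and only if $p>4$}. On the finer scale $|K|=O(r^4\log^\beta r)$, there is none for $\beta\leq4$ and there is one for each $\beta>6$. We do not decide the range $4<\beta\leq6$. Our examples are immersed, and we do not claim that they are proper in a ball.

The idea behind Theorem B comes from several complex variables. Charpentier and Kosi\'nski \cite{CK2} produce wild holomorphic functions by prescribing them on labyrinths, and on caps cut from a strictly convex body. The labyrinths go back to Globevnik \cite{Gl} and were simplified in \cite{AGL,CK1}. They rest, as does \cite{Na}, on the fact that a cap of width $\ell$ has depth of order $\ell^2$. Layers with $\sum\ell_k^2<\infty$ therefore fit in a ball, while crossing a cap in each layer costs a length of order $\sum\ell_k$, which may be infinite. In \cite{CK2} the function is supplied by the Oka--Weil theorem, which gives no estimates. We let the surface itself be the labyrinth. Its sheets are close to concentric spheres with caps cut off. A path enters each sheet through a neck inside a flat face, and cannot go on to the next layer before reaching the rim.

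For the gluing we borrow two known tools. Describing sheets by singular solutions of a linear equation, with poles along parallel circles, is due to Kapouleas \cite{Ka} and Kapouleas--McGrath \cite{KM}. The weighted analysis on the catenoid follows Mazzeo and Pacard \cite{MP}.

Section \ref{background} collects the facts on minimal surfaces that we need. Theorem A is proved in Section \ref{secA}, and Theorem B in Sections \ref{secsheets} and \ref{secB}.

\section{Background}\label{background}

Let $g$, $\nu$ and $A$ be the metric, a local unit normal and the second fundamental form of a minimal surface. The operator norm of $A$ is $\sqrt{-K}$, and
\begin{equation}\label{hess}
\nabla|X|^2=2X^\top,\qquad \nabla^2|X|^2=2g+2\langle X,\nu\rangle A,\qquad \Delta|X|^2=4.
\end{equation}
The third component of $\nu$ satisfies $\Delta\nu_3=2K\nu_3$ and $|\nabla\nu_3|^2=-K(1-\nu_3^2)$. Hence $\Delta\log(1+\nu_3)=K$, so \emph{the metric $(1+\nu_3)^2g$ is flat where $\nu_3>-1$}.

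The \emph{radial graph} of a function $u$ on a domain of $\Sp^2$ is $\{e^{u(\omega)}\omega\}$. Its area is $\int e^{2u}\sqrt{1+|\nabla u|^2}$, so it is minimal if and only if
\begin{equation}\label{mse}
\Delta u=2+Q(u),\qquad Q(u)=\frac{\nabla^2u(\nabla u,\nabla u)}{1+|\nabla u|^2}.
\end{equation}
We use the conformal coordinate $y(\omega)=2(\omega_1,\omega_2)/(1+\omega_3)$. For $q\in\Sp^2\setminus\{-e_3\}$, let $O_q$ be the rotation about a horizontal axis with $O_qe_3=q$. The \emph{chart at $q$} is $y\circ O_q^{-1}$, again written $y$. In this chart, the function $P=2\log(1+|y|^2/4)$ satisfies
\begin{equation}\label{P}
\Delta P=2,\qquad \log|\omega-q|=\log|y|-P/4 .
\end{equation}

Put $e_\theta=(\cos\theta,\sin\theta)$. The Jacobi operator of the catenoid $(\cosh s\,e_\theta,s)$, multiplied by $\cosh^2s$, is
\[
L=\partial_s^2+\partial_\theta^2+2\sech^2s .
\]
On $[-S,S]\times\Sp^1$ we use the weight $w(s)=(\cosh s/\cosh S)^{3/2}$. Let $[\psi]_k$ be the supremum over $s$ of the $\mathcal C^{k,1/2}$ norm of $\psi$ on $\{|s'-s|\leq1\}$, divided by $w(s)$. Let $\Pi$ be the projection onto the Fourier modes $e^{ij\theta}$ with $|j|\geq2$. The following estimate is of the kind used in \cite{MP}. For Schauder estimates and maximum principles we refer to \cite{GT}.

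\begin{lemma}\label{jacobi}
Let $S\geq2$, $f\in \mathcal C^{0,1/2}([-S,S]\times\Sp^1)$ and $g^\pm\in \mathcal C^{2,1/2}(\Sp^1)$. There is a unique $\psi$ such that $L\psi=f$, $\Pi\psi(\pm S,\cdot)=\Pi g^\pm$, and $\psi-\Pi\psi$ has zero Cauchy data at $s=0$. With $C$ independent of $S$,
\[
[\psi]_2\leq C\big([f]_0+\|\Pi g^+\|_{\mathcal C^{2,1/2}}+\|\Pi g^-\|_{\mathcal C^{2,1/2}}\big),\qquad |\psi-\Pi\psi|\leq C[f]_0 .
\]
\end{lemma}

\begin{proof}
After subtracting $\Pi g^\pm$ times cut-off functions supported near $s=\pm S$, which does not affect the low modes, we may assume $g^\pm=0$ and $[f]_0=1$. On the mode $j$, $L$ acts as $L_j=\partial_s^2-j^2+2\sech^2s$. For $|j|\geq2$ this operator obeys the maximum principle, and $L_jw\leq-(j^2-7/2)w$. So the Dirichlet solution satisfies $|\psi_j|\leq w/(j^2-7/2)$, which is summable in $j$.

The kernel of $L_0$ is spanned by $\tanh s$ and $s\tanh s-1$, and that of $L_{\pm1}$ by $\sech s$ and $\sinh s+s\sech s$. For $|j|\leq1$, variation of constants gives
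\[
|\psi_j(s)|\leq C\int_0^{|s|}e^{|s|-s'}w(s')\,ds'\leq Cw(s).
\]
Thus $|\psi|\leq Cw$, and local Schauder estimates finish the proof.
\end{proof}

We shall also need the Schauder--Tychonoff theorem: a continuous self-map of a non-empty compact convex subset of a Hausdorff locally convex space has a fixed point.

\section{Proofs of Theorems A and B}

\subsection{Minimal surfaces with slowly growing curvature}\label{secA}

Theorem A follows from a local statement.

\begin{prop}\label{local}
There are $c,\rho_0>0$ with the following property. Let $M$ be a complete minimal surface with $|X|\leq1$, and let $|X(x_0)|\geq1/2$. If $0<\rho\leq\rho_0$ and $K\geq-\rho^{-2}$ on the intrinsic ball $B(x_0,1)$, then some $x\in B(x_0,1)$ satisfies $|X(x)|^2\geq|X(x_0)|^2+c\sqrt\rho$.
\end{prop}

\begin{proof}[Proof of Theorem A]
Suppose that $M$ is bounded. A dilation does not affect the divergence of the integral, so we may assume $\sup|X|=1$. Choose $x_0$ with $|X(x_0)|\geq1/2$ and put $\rho_j=\min\{\rho_0,G(r(x_0)+j+1)^{-1/2}\}$. Proposition \ref{local} gives, inductively, points $x_{j+1}\in B(x_j,1)$ with $|X(x_{j+1})|^2\geq|X(x_j)|^2+c\sqrt{\rho_j}$. Hence $\sum\sqrt{\rho_j}<\infty$, which contradicts the hypothesis on $G$.
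\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Rotate so that $X(x_0)$ is a positive multiple of $e_3$. Set
\[
u=|X|^2,\qquad D=\frac1{200},\qquad t_0=\frac{\rho}{1000},\qquad s=\frac{\sqrt\rho}{1000},\qquad \varepsilon=\frac s{50}.
\]
We assume that $u\leq u(x_0)+\varepsilon D/4$ on $\overline B(x_0,D)$ and derive a contradiction for small $\rho$.

Let $\Omega=\{x\in B(x_0,2D):|\nabla u(x)|<1/50\}$. On $\Omega$ we have $|X^\top|<1/100$ and $|X-X(x_0)|<1/100$, hence $|e_3^\top|<1/25$. So $g_0=\frac14(1+|\nu_3|)^2g$ is a flat metric on $\Omega$, and $(0.99)^2g\leq g_0\leq g$. Let $\delta$ be the $g_0$-distance to $\partial\Omega$ in $\Omega$, extended by $0$ outside $\Omega$. It is $1$-Lipschitz for $g$.

Put $f(t)=\log t-t/s$ on $[t_0,s]$, and extend $f$ continuously by constants to $[0,\infty)$. Then $f$ is non-decreasing, $t_0^{-1}$-Lipschitz, and $\mathcal C^{1,1}$ on $(t_0,\infty)$. The oscillation of $s^2f$ is at most $s^2\log(s/t_0)\leq\varepsilon D/4$. Let $x_1$ maximize
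\[
u-s^2f(\delta)-\varepsilon\dist(x_0,\cdot)
\]
on $\overline B(x_0,D)$. Comparison with $x_0$ gives $\dist(x_0,x_1)\leq D/2$. With $\delta_1=\delta(x_1)$, the triangle inequality yields
\begin{equation}\label{slope}
u(x)-u(x_1)\leq s^2\big(f(\delta(x))-f(\delta_1)\big)+\varepsilon\dist(x_1,x),\qquad x\in B(x_1,D/2).
\end{equation}

\emph{Case 1: $\delta_1\leq2t_0$.} Within distance $3t_0$ of $x_1$ there is a point outside $\Omega$, and $|\nabla u|\geq1/50$ at that point. By \eqref{hess}, $\nabla^2u$ has operator norm at most $3/\rho$. So $|\nabla u(x_1)|\geq1/50-9/1000>1/100$. But \eqref{slope} gives $|\nabla u(x_1)|\leq s^2/t_0+\varepsilon<1/100$.

In the other two cases we use the exponential map of $g_0$ at $x_1$. It is a local isometry from the Euclidean disc $\{|z|<\delta_1\}$ to $\Omega$, and we regard $u$ and $\delta$ as functions of $z$. The Euclidean Laplacian of $u$ is at least $4$, so the mean of $u$ on $\{|z|=t\}$ is at least $u(x_1)+t^2$. The points of this circle are within $g$-distance $2t$ of $x_1$.

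\emph{Case 2: $\delta_1\geq s$.} Then $f(\delta)\leq f(\delta_1)$. Averaging \eqref{slope} over $|z|=t=s/2$ gives $t^2\leq2\varepsilon t$, which is false.

\emph{Case 3: $2t_0<\delta_1<s$.} The $1$-Lipschitz function $\delta$ extends to the closed disc. Its infimum is $0$, since every path from $x_1$ of $g_0$-length less than $\delta_1$ lifts to the disc. So it vanishes at a boundary point, say $z=\delta_1$. Therefore
\[
f(\delta(z))\leq F(z):=f(|z-\delta_1|),\qquad F(0)=f(\delta_1).
\]
Let $t=\delta_1/2$. On $\{|z|\leq t\}$ the function $F$ is $\mathcal C^{1,1}$. Its Laplacian equals $-1/(s|z-\delta_1|)$ where $|z-\delta_1|<s$, and $0$ elsewhere. On the sector $|\arg z|\leq\pi/3$ we have $|z-\delta_1|\leq\delta_1$, so there the Laplacian is at most $-1/(s\delta_1)$. By Green's formula, the mean of $F$ on $\{|z|=t\}$ is at most
\[
f(\delta_1)-\frac13\cdot\frac{t^2}{4s\delta_1}=f(\delta_1)-\frac t{24s}.
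\]
Averaging \eqref{slope} gives $0\leq-st/24+2\varepsilon t$, that is, $\varepsilon\geq s/48$. This is false too.
\end{proof}

\subsection{Spheres with flat caps}\label{secsheets}

Here we prepare one sheet of the labyrinth. Let $\ell>0$ be small and put
\[
\Lambda=\log(1/\ell),\qquad a=\ell^{3/2},\qquad b=\ell/\Lambda^2.
\]
The constants $C$ and those in $O(\cdot)$ are absolute, and $o(\cdot)$ refers to $\ell\to0$. We write $A\lesssim B$ for $|A|\leq C\Lambda^CB$. The colatitude and longitude on $\Sp^2$ are $\varphi$ and $\theta$.

\begin{lemma}\label{sheet}
For small $\ell$ there are a finite set $Z=Z(\ell)\subset\{\ell\leq\varphi\leq\pi-\ell\}$, numbers $t_q=(1+o(1))\ell^2/\Lambda$ for $q\in Z$, and a function $U_*$, with the following properties. The set $Z$ is $\ell/\Lambda$-separated and $2\ell$-dense in $\Sp^2$. Given $p$ with $|y(p)|\leq3\ell/4$ and $t\in[0,2\ell^2/\Lambda]$, put
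\[
U=(1+t/4)U_*+t\log|\cdot-p|,\qquad m_p=t,\qquad m_q=-(1+t/4)t_q\quad(q\in Z),
\]
and call the points of $Z\cup\{p\}$ poles. Then:
\begin{enumerate}[(i)]
\item $\Delta U=2$ off the poles. At distance $\varrho\geq a$ from the set of poles, $|U|\leq C\ell^2$ and $|\nabla^jU|\leq C\ell^2\varrho^{-j}$ for $j=1,2,3$.
\item In the chart at a pole $q$ we have $U=m_q\log|y|+P+h_q$ for $|y|\leq\ell/(3\Lambda)$, where $h_q$ is harmonic and $|\nabla h_q|\leq C\ell$.
\item $|\nabla h_q(0)|\leq3\ell/5$ for every $q\in Z$.
\item For each $t$ and each $\xi\in\R^2$ with $|\xi|\leq2\ell/3$, exactly one $p$ gives $\nabla h_p(0)=\xi$. It depends continuously on $(t,\xi)$.
\end{enumerate}
\end{lemma}

The vector $\nabla h_q(0)$ will be the tilt of the neck at $q$. The construction can be repeated indefinitely because the tilts produced in (iii) are smaller than those accepted in (iv).

\begin{proof}
Choose $d=(1+o(1))\ell/\sqrt\Lambda$ such that $n=(\pi-2\ell)/d$ is an integer, and let $\varphi_j=\ell+jd$ for $0\leq j\leq n$. Let $V(\varphi)$ be the continuous function on $\Sp^2$ that vanishes on these parallels and solves $\Delta V=2$ elsewhere. In the northern cap, $V=P+\mathrm{const}$ and $V'=2\tan(\varphi/2)$. The southern cap is symmetric. In each band, $V'$ has a zero and $(V'\sin\varphi)'=2\sin\varphi$, so $V'=O(d)$ and $V''=2+o(1)$. Hence $V=O(\ell^2)$, and the jumps $J_j=V'(\varphi_j-)-V'(\varphi_j+)$ satisfy
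\[
J_0=J_n=(1+o(1))\ell,\qquad J_j=(2+o(1))d\quad(0<j<n).
\]
Put $n_j=\lceil J_j\sin\varphi_j/d^2\rceil$ and $t_j=J_j\sin\varphi_j/n_j$. Then $n_j\to\infty$ and $t_j=(1+o(1))d^2$, uniformly in $j$. Let $Z$ consist of the points $q$ with $\varphi=\varphi_j$ and $n_j\theta\in2\pi\mathbb Z$, and set $t_q=t_j$. Their spacing along the parallel is $(2\pi+o(1))d^2/J_j$, so $Z$ is separated and dense as stated.

In the coordinate $x=\log\tan(\varphi/2)$ the metric is $\sin^2\varphi\,(dx^2+d\theta^2)$, with $\sin\varphi=\sech x$. Let $x_j$ correspond to $\varphi_j$, and define
\begin{align*}
W_j&=-t_j\log\big|1-e^{-n_j(|x-x_j|+i\theta)}\big|\\
&=-t_j\log\Big|2\sinh\frac{n_j(x-x_j+i\theta)}2\Big|+\frac{t_jn_j}2|x-x_j| .
\end{align*}
The last term cancels the jump of $V'$ at $\varphi_j$, and $W_j$ extends harmonically to $\pm e_3$. So $U_*=V+\sum W_j$ solves $\Delta U_*=2$ off $Z$, with singularity $-t_q\log|y|$ at $q$. By \eqref{P}, $\Delta U=2$ off the poles.

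Put $D_j=|\varphi-\varphi_j|$ and $E=e^{|x-x_j|}$. Since $\log\sech$ is $1$-Lipschitz, we have $\sin\varphi_j/\sin\varphi\leq E$ and $E-1\geq D_j/\sin\varphi_j$. The binomial formula gives
\[
E^{n_j-1}-1\geq\tfrac13n_j^2(E-1)^2\geq \tfrac13J_j^2D_j^2/d^4 .
\]
As $J_j\geq d$, we obtain
\begin{equation}\label{far}
|\nabla W_j|\leq\frac{J_jE}{E^{n_j}-1}\leq\frac{3d^3}{D_j^2},\qquad |W_j|\leq\frac{t_j}{E^{n_j}-1}\leq\frac{Cd^4}{D_j^2}.
\end{equation}
So the parallels with $D_j\geq d/2$ contribute $O(d)$ to $\nabla U_*$ and $O(d^2)$ to $U_*$. If $D_j<d/2$, the formula for $W_j$ gives $|\nabla W_j|\leq Cd^2/\varrho$, and also $|W_j|\leq Cd^2\Lambda$ when $\varrho\geq a$. The term $t\log|\cdot-p|$ obeys the same two bounds. Altogether, $|U|\leq C\ell^2$ for $\varrho\geq a$, and
\[
|\nabla U|\leq C(\ell+d^2/\varrho)\quad\text{everywhere}.
\]
Since $\varrho\leq2\ell$, interior estimates give (i). The maximum principle for $\nabla h_q$ gives (ii).

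Let $q\in Z$ lie on the $j$-th parallel. In $\nabla h_q(0)$, the other parallels contribute $O(d)$, and the pole $p$ contributes $O(d^2/\ell)$. With $\zeta=x-x_j+i(\theta-\theta_q)$, the $\sinh$ term in $W_j$ is $-t_j\log|n_j\zeta|$ up to second order. The function $\log|\zeta/y|$ has gradient $O(1/\ell)$ at $q$, because $\zeta$ is a conformal coordinate on $\{|y|<\ell/2\}$. This contributes $O(d^2/\ell)$ as well. What remains is $V+t_jn_j|x-x_j|/2$, whose derivative at $\varphi_j$ is the mean of the two one-sided derivatives of $V$. Its modulus is at most $\ell/2+o(\ell)$. This proves (iii).

Finally, $\nabla h_p(0)=(1+t/4)O_p^{-1}\nabla U_*(p)$ and $O_p^{-1}\nabla V(p)=y(p)$. By \eqref{far}, $\sum W_j$ is harmonic with gradient $O(d)$ on $\{|y|\leq0.9\ell\}$, so its Hessian is $o(1)$ on $\{|y|\leq3\ell/4\}$. Hence $\nabla h_p(0)-y(p)$, as a function of $y(p)$, has size $o(\ell)$ and Lipschitz constant $o(1)$. The contraction principle gives (iv).
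\end{proof}

From now on, $\varrho$ is the maximum of $a$ and the distance to the set of poles. Let $|f|_k(\omega)$ be the $\mathcal C^{k,1/2}$ norm of $f$ on the disc of centre $\omega$ and radius $\varrho(\omega)/10$, rescaled to unit size. Put
\[
\|f\|_0=\sup_\omega\varrho(\omega)^3|f|_0(\omega),\qquad \|v\|_2=\sup_\omega\varrho(\omega)\,|v-v(\omega)|_2(\omega).
\]
We divide $\Sp^2$ into cells $C_q$, one for each pole. The cell $C_p$ is $\{\varphi<0.85\ell\}$, and the rest is divided according to the nearest point of $Z$. For the first sheet of the labyrinth we will have $t=0$. In that case $p$ is not counted as a pole, and the whole sphere is divided by nearest points. Each cell has diameter $O(\ell)$ and contains the disc of Lemma \ref{sheet}(ii) about its pole. Let $I_q(f)=\int_{C_q}f$. Let $\phi_q$ be a fixed bump function of $y/a$ in the chart at $q$, supported in $\{|y|\leq a\}$ and normalized to have integral $1$.

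\begin{lemma}\label{poisson}
We have $I_q(f)\lesssim\|f\|_0/a$. The solution with mean zero of
\begin{equation}\label{eqv}
\Delta v=f-\sum_qI_q(f)\phi_q
\end{equation}
satisfies $\|v\|_2\lesssim\|f\|_0$ and $\sup|v|\lesssim\ell^{-2}\|v\|_2$.
\end{lemma}

\begin{proof}
Let $\|f\|_0=1$ and $\varrho_q=\max\{a,|\cdot-q|\}$. On $C_q$ we have $\varrho_q\lesssim\varrho$, so $I_q(f)\lesssim\int\varrho_q^{-3}\lesssim1/a$. The function $f_q=f1_{C_q}-I_q(f)\phi_q$ has integral $0$, and $f_q\lesssim\varrho_q^{-3}$. We have $v=\sum v_q$, where
\[
v_q(\omega)=\frac1{2\pi}\int\log|\omega-\omega'|\,f_q(\omega')\,d\omega'.
\]
We claim that $\nabla v_q\lesssim\varrho_q^{-2}$. This is immediate if $\varrho_q(\omega)\leq4a$. Otherwise, subtract $\log|\omega-q|$ from the kernel. The gradient of the new kernel is at most $C|\omega'-q|\,\varrho_q(\omega)^{-2}$ when $|\omega'-q|\leq\varrho_q(\omega)/2$. Elsewhere it is at most $C(|\omega-\omega'|^{-1}+\varrho_q(\omega)^{-1})$. Integration against $\varrho_q(\omega')^{-3}$ proves the claim.

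By the separation of the poles, $\sum_q\varrho_q^{-2}\lesssim\varrho^{-2}+\ell^{-2}\lesssim\varrho^{-2}$. Schauder estimates now give $\|v\|_2\lesssim1$. For the last assertion, join any two points by a path of bounded length that avoids the discs of Lemma \ref{sheet}(ii), except for radial segments at its ends. Along it, $\int\varrho^{-2}\lesssim a^{-1}+\ell^{-2}\lesssim\ell^{-2}$.
\end{proof}

\subsection{A labyrinth of spheres and necks}\label{secB}

We shall prove the following more precise form of Theorem B.

\begin{thm}\label{labyrinth}
There is $\ell_*>0$ with the following property. Suppose that $0<\ell_0\leq\ell_*$ and
\[
0.99\,\ell_k\leq\ell_{k+1}\leq\ell_k,\qquad\sum\ell_k=\infty,\qquad\sum\ell_k^2<\infty .
\]
Then there are a complete bounded minimal surface $M$ of genus zero, compact sets $M_k$ covering it, and constants $c_1,C_1>0$ such that, on $M_k$,
\[
|K|\leq C_1\ell_k^{-4}\log^2(1/\ell_k),\qquad r\geq c_1(\ell_1+\dots+\ell_{k-1}).
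\]
\end{thm}

We first describe the necks. Let $\ell^2/(2\Lambda)\leq\tau\leq2\ell^2/\Lambda$, let $\xi\in\R^2$ with $|\xi|\leq\ell$, and put $R=\tau\cosh s$. Let $S>0$ satisfy $b/2\leq R(S)\leq2b$. Let $T$ be the rotation about a horizontal axis taking $e_3$ to $(-\xi,1)/\sqrt{1+|\xi|^2}$. On $[-S,S]\times\Sp^1$ consider the catenoid and its normal
\[
Y=e_3+T(Re_\theta,\tau s),\qquad\nu=T(-\sech s\,e_\theta,\tanh s).
\]
Fix a smooth odd non-decreasing function $\eta(s)$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\mu=\eta\tanh s+1-|\eta|$, so that $\tanh1\leq\mu\leq1$. Given a function $\psi$, define
\[
Y_\psi=e^{\eta\psi/\mu}\,Y+(1-|\eta|)(\psi/\mu)\,\nu .
\]

\begin{lemma}\label{neck}
Let $\ell$ be small and $[\psi]_2\leq\ell^2$.
\begin{enumerate}[(i)]
\item $Y_\psi$ is an immersion with $|K|\leq C\tau^{-2}$ and $\log|Y_\psi|=O(\ell^2)$.
\item Its mean curvature $H=\operatorname{tr}A$ satisfies $R^2H=L\psi+N(\psi)$, where $[N(\psi)]_0\lesssim\ell^3$.
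\item On each end $\{\pm s>0,\ R\geq a/2\}$, the radial projection of $Y_\psi$ is independent of $\psi$ and has the form $y=R(e_\theta+O(\ell))$. The end is the radial graph of
\[
u^\pm=\pm\tau\log(2|y|/\tau)+\xi\cdot y+P\pm\psi/\mu+O(\ell^3).
\]
Both error terms obey the same bounds after up to four differentiations in $(s,\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $S\leq2\Lambda$ and $T^{-1}e_3=(\xi,1)/\sqrt{1+|\xi|^2}$. Hence, with derivatives,
\begin{equation}\label{logY}
\log|Y|=\tau s+R\,\xi\cdot e_\theta+R^2/2+O(\ell^3),\qquad\langle Y,\nu\rangle=\tanh s+O(\ell).
\end{equation}
After translation and dilation by $1/R(s_0)$, the restrictions of $Y$ to $\{|s-s_0|\leq1\}$ have uniformly bounded derivatives and uniformly non-degenerate metrics. In this scale the perturbation has $\mathcal C^{2,1/2}$ norm at most $C\ell^2w/R\lesssim\ell$. Together with \eqref{logY}, this gives (i).

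The part of $Y_\psi-Y$ that is linear in $\psi$ has normal component $(1+O(\ell))\psi$. Since $Y$ is minimal, the linear part of $R^2H$ is $L\big((1+O(\ell))\psi\big)$. By Taylor's formula in the dilated picture, the remainder has local $\mathcal C^{0,1/2}$ norm at most $C(\ell^2w)^2/R\lesssim\ell^3w$. This proves (ii).

On the ends, $|s|\geq2$ and $Y_\psi=e^{\pm\psi/\mu}Y$. The horizontal part of $Y$ is $Re_\theta+O(\ell^3)$, and $|Y|+Y_3=2+O(\ell^2)$. This gives the formula for $y$. Also $|s|=\log(2R/\tau)+O(\tau^2/R^2)$, and $\tau^2/R^2=O(\ell)$. Thus $(\log|y|,\arg y)$ differs from $(|s|+\log(\tau/2),\theta)$ by $O(\ell)$, with derivatives. In particular the projection is an embedding. Substituting in \eqref{logY} gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{labyrinth}]
We arrange the pieces in a tree. There is one sheet of generation $0$. A sheet of generation $k$ uses Lemma \ref{sheet} with $\ell=\ell_k$. From each $q\in Z(\ell_k)$ on it, a neck leads to the pole $p$ of a new sheet of generation $k+1$. For this neck we use $\ell=\ell_k$, and we fix $S$ by $t_q\cosh S=b$. Each pole thus corresponds to one end of one neck. In the formulas below the sign is $-$ for the poles in $Z$ and $+$ for the poles $p$. Adjacent pieces have values of $\ell$ within one per cent of each other, which only affects the constants.

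\smallskip
\emph{Step 1: the unknowns.} To every pole $q$ of every sheet we attach $\alpha_q\in\R$ and $\lambda_q\in\R^2$, and to every neck a function $\psi$, subject to
\[
|\alpha_q|\leq\ell^{8/3},\qquad|\lambda_q|\leq\ell^{3/2},\qquad[\psi]_2\leq\ell^2 .
\]
Give each ball of functions the $\mathcal C^2$ topology. The product $\mathcal K$ of all these sets is compact and convex.

A point of $\mathcal K$ determines the parameters $(p,t)$ of each sheet and $(\tau,\xi)$ of each neck. We take $t=0$ in generation $0$, and require at each pole that
\begin{equation}\label{param}
\pm\tau=m_q+\alpha_q,\qquad\xi=\nabla h_q(0)+\lambda_q .
\end{equation}
Indeed, once a sheet is known, \eqref{param} at $q\in Z$ defines $\tau=(1+o(1))t_q$ and $\xi$, with $|\xi|\leq(3/5+o(1))\ell_k$. At the other end of the neck, \eqref{param} defines $t$. It then defines $p$ by Lemma \ref{sheet}(iv), since $3/5<0.99\cdot2/3$. So all the parameters stay in their ranges. Each is a continuous function of finitely many unknowns.

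In the chart at a pole $q$, regard the function $u^\pm$ of the corresponding end as a function on an annulus about $q$. Its outer boundary is the curve $\Gamma_q=\{s=\pm S\}$. Let $\tilde h_q$ be $h_q$ minus its affine Taylor polynomial at $0$, so that $\tilde h_q\lesssim|y|^2$. Define
\[
z_q=u^\pm-U\mp\tau\log(2/\tau)+h_q(0)-\alpha_q\log a .
\]
By \eqref{param} and Lemmas \ref{sheet}(ii) and \ref{neck}(iii),
\begin{equation}\label{z}
z_q=\alpha_q\log(|y|/a)+\lambda_q\cdot y-\tilde h_q\pm\psi/\mu+O(\ell^3).
\end{equation}
Where $|y|$ is comparable to $a$, we have $w\lesssim\ell^{3/4}$. Hence, in the rescaled $\mathcal C^{2,1/2}$ norm,
\begin{equation}\label{za}
z_q-\alpha_q\log(|y|/a)\lesssim\ell^{11/4}\qquad\text{on }\{a\leq|y|\leq5a\}.
\end{equation}

\smallskip
\emph{Step 2: correcting the sheets.} Let $\chi_q$ and $\beta_q$ be fixed cut-off functions of $|y|/a$ with values in $[0,1]$. We take $\chi_q=0$ for $|y|\leq a$ and $\chi_q=1$ for $|y|\geq2a$, while $\beta_q=1$ for $|y|\leq3a$ and $\beta_q=0$ for $|y|\geq4a$. On a given sheet put
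\[
f(v)=\sum_q\beta_q\Delta(\chi_qz_q)+\Big(1-\sum_q\beta_q\Big)Q(U+v),
\]
where $v$ has mean zero and $\|v\|_2\leq\ell^{33/8}$. By \eqref{za}, the first term has norm $\|\cdot\|_0\lesssim a\ell^{8/3}=\ell^{25/6}$. Near the support of the second term, $\nabla(U+v)$ has rescaled $\mathcal C^{1,1/2}$ norm at most $C\ell^2/\varrho$. Since $Q$ is cubic to leading order, the second term has norm at most $C\ell^6/a=C\ell^{9/2}$. Its Lipschitz constant with respect to $v$ is at most $C\ell^4/a^2=C\ell$.

By Lemma \ref{poisson} and the contraction principle, exactly one $v$ in this ball solves \eqref{eqv} with $f=f(v)$. It satisfies $\|v\|_2\lesssim\ell^{25/6}$ and $|v|\leq\ell^2$. Moreover $\int\beta_q\Delta(\chi_q\log(|y|/a))=2\pi$. So \eqref{za} and the bound on the second term give
\begin{equation}\label{alpha}
\alpha_q':=\alpha_q-\frac1{2\pi}I_q(f(v))\lesssim\ell^{11/4}.
\end{equation}

\smallskip
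\emph{Step 3: correcting the necks.} Let $E_q(\theta)$ be the restriction of $z_q-v$ to $\Gamma_q$. In this step $R$ and $\mu$ stand for their values at $s=S$. By \eqref{z} and the bound on $v$,
\begin{equation}\label{E}
E_q=\mathrm{const}+R\,\lambda_q\cdot e_\theta-\tilde h_q(Re_\theta)\pm\psi(\pm S,\theta)/\mu,
\end{equation}
up to an error $\lesssim\ell^3$ in $\mathcal C^{2,1/2}(\Sp^1)$. The function $\tilde h_q(Re_\theta)$ has only modes $|j|\geq2$, and its norm is at most $C\ell b$.

Let $\psi'$ be given by Lemma \ref{jacobi} with right-hand side $-N(\psi)$ and data $g^\pm=\psi(\pm S,\cdot)\mp\mu E_q$, where $q$ is the pole at the end $\pm$. By \eqref{E} and Lemma \ref{neck}(ii),
\begin{equation}\label{psi}
[\psi']_2\leq C\ell^2/\Lambda^2,\qquad\psi'-\Pi\psi'\lesssim\ell^3 .
\end{equation}
From \eqref{E} and \eqref{psi} we also get
\begin{equation}\label{lambda}
\lambda_q':=\lambda_q-\frac1{\pi R}\int_0^{2\pi}\Big(E_q\pm\frac{(\psi'-\psi)(\pm S,\theta)}\mu\Big)e_\theta\,d\theta\lesssim\ell^2 .
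\end{equation}

\smallskip
\emph{Step 4: a fixed point.} If $\ell_*$ is small, then \eqref{alpha}, \eqref{psi} and \eqref{lambda} show that $(\alpha,\lambda,\psi)\mapsto(\alpha',\lambda',\psi')$ maps $\mathcal K$ into itself. This map is continuous. Indeed, each of its coordinates depends on finitely many unknowns. When these converge, the corresponding $v$ and $\psi'$ stay bounded in $\mathcal C^{2,1/2}$, and their $\mathcal C^2$ limit points solve the limiting equations. The limit points of $v$ lie in the ball of Step 2, because $25/6>33/8$ and the norms for nearby $p$ are uniformly equivalent. Uniqueness then gives convergence.

Take a fixed point. From $\psi'=\psi$ we see that each neck is minimal and that $\Pi E_q=0$. From $\lambda_q'=\lambda_q$ it follows that $E_q$ is constant. From $\alpha_q'=\alpha_q$ we get $\Delta v=f(v)$, so $U+v$ solves \eqref{mse} outside the discs $\{|y|\leq4a\}$.

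Since $u^\pm$ also solves \eqref{mse}, we have $\Delta z_q=Q(U+z_q)$. On the whole disc bounded by $\Gamma_q$ it follows that
\[
\Delta(v-\chi_qz_q)=(1-\beta_q)\big(Q(U+v)-Q(U+z_q)\big).
\]
As $\chi_q=1$ on the support of $1-\beta_q$, this is a linear elliptic equation for $v-\chi_qz_q$, with bounded coefficients and no term of order zero. The boundary values are constant, so the solution is constant. Hence $U+v-u^\pm$ is constant between $\{|y|=2a\}$ and $\Gamma_q$.

\smallskip
\emph{Step 5: the surface.} Realize each sheet as the radial graph of $U+v$ outside the discs $\{|y|<5a\}$. By Step 4, a collar of each of its boundary circles coincides with a collar of the corresponding neck, up to a rotation and a dilation about $0$. The pieces form a tree, so we can move them successively by such maps and identify the collars. We obtain a minimal surface $M$ of genus zero without boundary, smooth by elliptic regularity. Let $M_k$ be the union of the sheets of generation $k$ and of the necks leaving them. Take the base point on the first sheet.

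Before a piece of $M_k$ is moved, $\log|X|=O(\ell_k^2)$ on it. Since $\sum\ell_k^2<\infty$, the dilation factors and $|X|$ are bounded above and below by positive constants. In particular $M$ is bounded. On a sheet, $|\nabla^2(U+v)|\leq C\ell^2/a^2=C/\ell$. Together with Lemma \ref{neck}(i), this gives the bound on $K$.

A path from the base point to $M_k$ crosses a sheet of each generation $j=1,\dots,k-1$, from the circle about $p$ to a circle about a point of $Z$. These circles are at spherical distance at least $\ell_j/5$, and the radial projection is Lipschitz on $X(M)$. This gives the bound on $r$. Since $\sum\ell_j=\infty$, each closed intrinsic ball lies in finitely many of the compact sets $M_k$. Hence $M$ is complete.
\end{proof}

\begin{proof}[Proof of Theorem B]
Put $\gamma=G^{-1/4}\sqrt{\log G}$. The hypothesis forces $G\to\infty$. So we can choose $r_0>0$ such that, on $[r_0,\infty)$, $\gamma$ is non-increasing, $\gamma\leq\ell_*$, and $\gamma^{-4}\log^2(1/\gamma)\leq G$. Define
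\[
\ell_0=\gamma(r_0),\qquad r_{k+1}=r_k+\ell_k,\qquad\ell_{k+1}=\max\{0.99\,\ell_k,\ \gamma(r_{k+1})\}.
\]
Then $(\ell_k)$ is non-increasing and $\ell_k\geq\gamma(r_k)$, so $r_k\to\infty$. If $k\geq1$ and $\ell_k=\gamma(r_k)$, then $\ell_k^2\leq\int_{r_{k-1}}^{r_k}\gamma$. At all other indices the sequence decreases by the factor $0.99$. Hence $\sum\ell_k^2<\infty$.

Theorem \ref{labyrinth} gives a complete bounded minimal surface with $|K|\leq C_1G(r_k)$ and $r\geq c_1(r_k-r_1)$ on $M_k$. After dilation by a factor $\kappa\geq2/c_1$, it satisfies
\[
|K|\leq C_1\kappa^{-2}G(r/2+r_1)\leq C_1\kappa^{-2}\max\{G(r),G(2r_1)\}.
\]
For large $\kappa$ this is at most $G(r)$. The universal cover is a complete bounded minimal disc. It obeys the same bound, because the covering map does not increase distances and $G$ is non-decreasing.
\end{proof}

\subsubsection*{A remark on area}
Let $\mathcal A(r)$ be the area of the intrinsic ball of radius $r$. A complete surface with $\int^\infty r\,dr/\log\mathcal A(r)=\infty$ is stochastically complete \cite{Gr}, and then carries no bounded function with Laplacian $4$ \cite{PRS}. So no complete bounded minimal surface has $\log\mathcal A(r)=O(r^2\log r)$.

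Our construction shows that this exponent $2$ is sharp. Apply Theorem \ref{labyrinth} with $\ell_k=(k+k_0)^{-1/2}/\log(k+k_0)$, where $k_0$ is large. Each piece has bounded area, and a sheet of generation $j$ has at most $\ell_j^{-3}$ necks. Hence $M_0\cup\dots\cup M_k$ has area $\exp(O(k\log k))$. The ball of radius $r$ only meets generations $k=O(r^2\log^2r)$. This bounded surface therefore has $\log\mathcal A(r)=O(r^2\log^3r)$.

\end{document}
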